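\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\R}{\mathbb{R}}

\title{Polyhedral Surfaces with Convex Faces\\Have Almost-Linear Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
How large can the genus of a polyhedral surface in $\R^3$ be if the surface consists of $n$ convex polygons? McMullen, Schulz and Wills showed in 1983 that it can be $\Omega(n\log n)$. The known upper bounds exceed this by a polynomial factor.

We prove that, for every $\varepsilon>0$, a closed polyhedral surface with $n$ convex faces has $O(n^{1+\varepsilon})$ edges. Hence, the maximum genus is $n^{1+o(1)}$.
\end{abstract}

%======================================================
\section{Introduction}
%======================================================

A basic problem on polyhedral surfaces is to determine which numbers of vertices, edges and faces occur when a surface is embedded in $\R^3$ with flat convex faces~\cite{Ziegler}; see~\cite{BrehmSchulte} for a survey. Combinatorics alone imposes little. By the Map Color Theorem~\cite{Ringel}, there are closed orientable surfaces divided into $n$ pairwise adjacent faces, and their genus is $\Theta(n^2)$. Convexity of the faces is known to impose further restrictions~\cite{BGH,BetkeGritzmann}, and the question is how much of this quadratic growth survives.

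The best-known construction goes back to McMullen, Ch.~Schulz and Wills~\cite{MSW}. For every $p\ge 4$, they embedded a closed surface made of $n=2^p$ convex $p$-gons. It has $\frac12 n\log_2 n$ edges and genus $1+(p-4)2^{p-3}$; see also R\"orig and Ziegler~\cite{RoerigZiegler}. These surfaces answered a question of Barnette, who had asked whether all faces of a polyhedron can have arbitrarily many sides (see~\cite{Arseneva}).

Upper bounds have been obtained from the graph of adjacencies between faces. Arseneva et al.~\cite{Arseneva} proved that this graph contains no $K_{5,81}$, so that it has $O(n^{9/5})$ edges, and they asked to narrow the gap to $\Omega(n\log n)$. A.~Schulz~\cite{Schulz} excluded $K_{3,250}$, which gives $O(n^{5/3})$. Both bounds hold for surfaces with or without boundary. For closed surfaces they bound the genus, but they leave its exponent undetermined.

\runin{Our contribution.} We show that this exponent is $1$. Our bound also applies to surfaces with boundary, provided that the boundary edges are counted along with the faces.

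\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every polyhedral surface in $\R^3$ with $n$ convex faces and $b$ boundary edges has at most $C_\varepsilon\, n^{\varepsilon}(n+b)$ edges.
\end{theorem}

\noindent By Euler's formula, the genus of a closed connected polyhedral $2$-manifold is at most half its number of edges. Thus, the surfaces of~\cite{MSW} are optimal up to a subpolynomial factor.

\begin{corollary}\label{cor:genus}
The maximum genus of a closed connected polyhedral $2$-manifold in $\R^3$ with at most $n$ convex faces is $n^{1+o(1)}$. If every face of such a manifold has at least $p$ sides, then it has $p^{\omega(1)}$ faces.
\end{corollary}

\noindent Our proof does not look for a forbidden subgraph. We cut space into parallel slabs and show that refining the slabs increases the number of occupied parts of the faces only slowly. To this end, we sort the faces into families whose projections follow a common convex curve. The faces of a family overlap in projection, so they form a stack in space. Two of them can have a common neighbor only if their planes cross near the rim of the stack, and an encoding argument limits how often this happens.

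Several of our tools are standard. We decompose orders as in segment trees~\cite{deBerg}; such decompositions also underlie the almost-linear incidence bounds in~\cite{Basit,ChanHarPeled}. We extract rapidly growing sequences by Ramsey's theorem~\cite{Ramsey}, as in, e.g.,~\cite{BukhMatousek}. Point sets all of whose transversals are in convex position, which arise in Section~\ref{ssec:aligned}, were studied by B\'ar\'any and Valtr~\cite{BaranyValtr}.

\runin{Paper structure.} Section~\ref{sec:prelim} fixes the terminology and states our main estimate, which concerns a single system of slabs. In Section~\ref{sec:creases}, we group the edges into clusters and establish their properties. Section~\ref{sec:proof} proves the estimate and derives Theorem~\ref{thm:main}. Section~\ref{sec:conclusions} lists what remains open.

%======================================================
\section{Preliminaries}\label{sec:prelim}
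%======================================================

\textbf{Basic definitions.} Logarithms are binary. A \emph{polygon} is a $2$-dimensional convex polytope in $\R^3$. Its \emph{corners} and \emph{sides} are its faces of dimension $0$ and $1$; in particular, no two sides are collinear. As in~\cite{Arseneva}, a \emph{polyhedral surface} with convex faces is a finite set of polygons, called \emph{faces}, such that any two are disjoint or meet in a common corner or a common side, and no side belongs to three faces. Its \emph{vertices} and \emph{edges} are the corners and the sides of its faces. A \emph{boundary edge} belongs to only one face, and the surface is \emph{closed} if it has no such edge.

A \emph{crease} is an edge shared by two faces that are not coplanar. The faces in any one plane have a simple planar adjacency graph. Hence, in a surface with $n$ faces, at most $3n$ edges are neither creases nor boundary edges.

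From now on, we fix a surface with $n$ faces and $b$ boundary edges. It has at most $\binom n2+b$ edges, so Theorem~\ref{thm:main} is trivial for $b>n^2$. We assume $b\le n^2$ and let $N=2^H$ be the power of two with $2n^2\le N<4n^2$. The numbers of faces, edges and vertices are then at most $N$.

\runin{Chains and slabs.} We use coordinates $(t,x,z)$ in which distinct vertices have distinct $t$-coordinates. The words \emph{left} and \emph{right} refer to $t$. The leftmost and the rightmost corner of a face split its boundary into two $t$-monotone paths, called \emph{chains}. We regard chains of different faces as different, so there are $2n$ chains and every crease lies on two of them.

A \emph{slab system} consists of at most $N$ pairwise disjoint bounded open intervals of the $t$-axis, called \emph{slabs}, and of a set $E$ of creases, each of which has its $t$-range inside a slab. For a chain and a slab, the creases of $E$ on this chain and in this slab form a \emph{piece}, provided that there is at least one. Every crease of $E$ lies in two pieces, one for each of its chains. Most of the paper is devoted to the following estimate.

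\begin{theorem}\label{thm:slabs}
For every $\delta>0$ there is a constant $C$, depending only on $\delta$, such that every slab system with $m$ pieces, each of at most $K$ creases, satisfies
\[
|E|\le C N^{\delta}(m+Kn).
\]
\end{theorem}

\runin{Blocks.} Let $Y$ be a totally ordered set with at most $B^h$ elements, where $B\ge2$ and $h\ge1$ are integers. Number its elements $0,1,2,\dots$ in increasing order, and write each number with $h$ digits in base $B$. A \emph{block of depth $d$} is a non-empty set consisting of all elements with given first $d$ digits. Its \emph{children} are the blocks of depth $d+1$ that it contains. Blocks are intervals of $Y$, and two blocks that intersect are nested. For $B=2$ and $h=H$ we speak of \emph{binary blocks}.

An increasing sequence in $Y$ of length at least two is \emph{spread} if its terms lie in distinct children of one block. Its \emph{type} is this block together with the list of these children. Subsequences of length at least two are again spread.

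\begin{lemma}\label{lem:blocks}
Let $q\ge2$.
\begin{enumerate}
\item[(i)] If $|Y|\le N$, every interval of $Y$ is a disjoint union of at most $2H$ binary blocks.
\item[(ii)] Every set of more than $q^h$ elements of $Y$ contains a spread sequence of length $q$.
\item[(iii)] The spread sequences of length $q$ through a given element have at most $hB^q$ types.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If the interval is not $Y$, take the blocks inside it whose parents are not inside it. There are at most two of each depth $1,\dots,H$. (ii) Otherwise, every block has fewer than $q$ children that meet the set, so the set has at most $q^h$ elements. (iii) There are at most $h$ choices for the block and $B^q$ for the list.\qed
\end{proof}

%======================================================
\section{Properties of Creases}\label{sec:creases}
%======================================================

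We study the surface through its projection to the $(t,x)$-plane. Call a face $P$ \emph{non-vertical} if its plane is the graph of an affine function $z=z_P(t,x)$. One chain of such a face projects to the graph of a convex function $x(t)$, and the other to the graph of a concave function. We call the chains \emph{convex} and \emph{concave} accordingly.

A set of creases is \emph{two-sided} if, after one invertible linear change of the coordinates $(x,z)$, each of its creases belongs to two non-vertical faces and lies on one convex and one concave chain.

\begin{lemma}\label{lem:twosided}
The creases can be partitioned into two-sided sets such that every chain has creases in at most $H+1$ of the sets.
\end{lemma}
\begin{proof}
Choose $(x,z)$ so that all faces are non-vertical, and let $\mu_P$ be the coefficient of $x$ in $z_P$. Within a plane of constant $t$, one enters $P$ from its convex chain in the direction $u=(1,\mu_P)$, and from its concave chain in the direction $u=-(1,\mu_P)$. Suppose that a linear form $\xi(x,z)$ with $\xi(u)\ne0$ is taken as the new $x$-coordinate. Then $P$ remains non-vertical, and the chain becomes convex if $\xi(u)>0$ and concave if $\xi(u)<0$.

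The creases that already lie on one convex and one concave chain form the first set. Consider any other crease, with faces $P$ and $Q$. We have $\mu_P\neq\mu_Q$, since otherwise both planes would be spanned by the crease and the direction $(0,1,\mu_P)$. In the ordered set of all values $\mu$, exactly one binary block has $\mu_P$ and $\mu_Q$ in different children. Assign the crease to this block.

Let $\lambda$ be a real number strictly between the two children of a block. For each crease assigned to the block, the form $\xi=z-\lambda x$ has opposite signs on the directions $u$ of its two chains. Hence, these creases form a two-sided set. Finally, each value $\mu_P$ lies in $H$ blocks of depth less than $H$.\qed
\end{proof}

\noindent Until the end of Section~\ref{ssec:decomposition}, we fix a slab system with $m$ pieces of at most $K$ creases each, in which $E$ is two-sided. We use coordinates that witness this.

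For $e\in E$, let $p_e$ be the projection of the midpoint of $e$, and let $t_e$ be its $t$-coordinate. Let $x=\ell_e(t)$ be the line through the projection of $e$, and let $v_e$ be its slope. For $\tau\in\R$, put $w^\tau_e=-\ell_e(\tau)$, so that
\[
\ell_e(t)=v_e\,(t-\tau)-w^\tau_e .
\]
The first property is immediate from the convexity of the faces.

\begin{property}\label{prp:lines}
Let $e,f\in E$ lie on a common chain, with $t_e<t_f$. Then $v_e<v_f$ if the chain is convex, and $v_e>v_f$ if it is concave. The lines $\ell_e$ and $\ell_f$ meet at some $t=c$ with $t_e<c<t_f$, and therefore
\[
\ell_f(t)-\ell_e(t)=(v_f-v_e)(t-c),\qquad w^\tau_f-w^\tau_e=(v_f-v_e)(c-\tau).
\]
\end{property}

\runin{Hosts and clusters.} Let $Y=\{v_e: e\in E\}$. The \emph{range} of a piece is the interval of $Y$ from the smallest to the largest slope of its creases. Using Lemma~\ref{lem:blocks}(i), partition each range into at most $2H$ binary blocks. For $e\in E$, each of the two pieces of $e$ has one block that contains $v_e$, and these two blocks are nested. The piece with the smaller block is the \emph{guest piece} of $e$, and the other is its \emph{host piece}; ties are broken arbitrarily. We use the words guest and host also for the corresponding chains and faces.

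Let $P$ be the host face and $Q$ the guest face of $e$. Since $e$ is a side of $Q$, the face $Q$ lies in exactly one of the halfspaces $z\ge z_P$ and $z\le z_P$. Call $e$ \emph{positive} in the first case and \emph{negative} in the second. Two creases belong to the same \emph{cluster} if they have the same guest piece, their slopes lie in the same block of that piece, and they have the same sign.

\begin{property}\label{prp:clusters}
There are at most $4Hm$ clusters. The creases of a cluster lie in one slab, have the same guest chain, and have distinct host faces. If $e$ and $f$ are in the same cluster, then $v_f$ is in the range of the host piece of $e$.
\end{property}
\begin{proof}
There are $m$ pieces, at most $2H$ blocks per piece, and two signs. The host faces are distinct because two faces share at most one side. The slope $v_f$ lies in the guest block of $e$, which is contained in the host block of $e$.\qed
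\end{proof}

\begin{property}\label{prp:planes}
Let $e$ and $e'$ be creases of one cluster, with host faces $P$ and $P'$. Then $z_{P'}-z_P\le0$ at one of the points $p_e$ and $p_{e'}$.
\end{property}
\begin{proof}
Let $Q$ be the guest face. If the creases are positive, then $z_{P'}(p_e)\le z_Q(p_e)=z_P(p_e)$. If they are negative, then $z_{P'}(p_{e'})=z_Q(p_{e'})\le z_P(p_{e'})$.\qed
\end{proof}

\noindent Both properties remain true, for the same hosts and clusters, under the reflections $x\mapsto-x$ and $t\mapsto-t$. The first reflection exchanges convex and concave chains. Hence, it suffices to count the set $E^+$ of creases of $E$ whose host chain is convex. The second reflection preserves $E^+$, so the next property holds for either orientation of the $t$-axis. It will allow one crease to represent its whole cluster.

\begin{property}\label{prp:first}
Let $e,e'\in E^+$ have the same host chain, with the slab of $e$ to the left of the slab of $e'$. Let $f$ be the leftmost crease of the cluster of $e$, and let $\tau$ be to the left of the slab of $e$. Then
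\[
v_e\le v_f<v_{e'}\qquad\text{and}\qquad w^\tau_e\le w^\tau_f<w^\tau_{e'} .
\]
\end{property}
\begin{proof}
By Property~\ref{prp:lines}, $v_{e'}>v_e$ and $w^\tau_{e'}-w^\tau_e=(v_{e'}-v_e)(c'-\tau)$ for some $c'>t_e>\tau$. This settles the case $f=e$. Otherwise, $f$ precedes $e$ on a concave chain. Thus $v_f>v_e$, and $w^\tau_f-w^\tau_e=(v_f-v_e)(c-\tau)$ for some $c$ with $\tau<t_f<c<t_e$. By Property~\ref{prp:clusters}, $v_f$ is at most the largest slope in the host piece of $e$, which is less than $v_{e'}$. Comparing the two products factor by factor gives $0<w^\tau_f-w^\tau_e<w^\tau_{e'}-w^\tau_e$.\qed
\end{proof}

%======================================================
\section{Proof of the Upper Bound}\label{sec:proof}
%======================================================

We count the creases of $E^+$ in short sequences, called rows. In Section~\ref{ssec:aligned}, we define aligned families of rows by comparisons of the values $t$, $v$ and $w$, and we show that their host faces overlap in projection. In Section~\ref{ssec:stack}, we use the disjointness of the faces to bound the size of an aligned family by the number of clusters that it meets. In Section~\ref{ssec:decomposition}, we distribute most creases among aligned families so that each cluster meets few families. Section~\ref{ssec:slabs} combines these steps into Theorem~\ref{thm:slabs}. The boundary edges play a role only in Section~\ref{ssec:final}, where we deduce Theorem~\ref{thm:main}.

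%======================================================
\subsection{Aligned families}\label{ssec:aligned}
%======================================================

\begin{definition}\label{def:aligned}
A \emph{row} of length $L$ is a sequence $(e_1,\dots,e_L)$ of creases of $E^+$ with the same host face. A family of rows of length $L$ is \emph{aligned} if there are an orientation of the $t$-axis and a number $\tau$ such that, for any two rows $(e_i)$ and $(e'_i)$ of the family, not necessarily distinct, and all $i<j$,
\[
0<2(t_{e_i}-\tau)\le t_{e'_j}-\tau,\qquad v_{e_i}<v_{e'_j},\qquad w^\tau_{e_i}<w^\tau_{e'_j}.
\]
\end{definition}

\noindent Within one row, each midpoint lies above the lines of the other creases, where \emph{above} refers to the $x$-coordinate. The next lemma shows that, in an aligned family, this remains true across rows for indices that are not too close.

\begin{lemma}\label{lem:above}
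Let $(e_i)$ and $(e'_i)$ be rows of an aligned family. If $|i-j|\ge4$, then $p_{e'_j}$ lies strictly above $\ell_{e_i}$.
\end{lemma}
\begin{proof}
Orient the $t$-axis as in Definition~\ref{def:aligned} and translate it so that $\tau=0$. Write $v_k,w_k$ for the values of $e_k$, and $v'_k,w'_k$ for those of $e'_k$. Put $T=t_{e'_j}>0$, $y_k=v_kT-w_k$ and $y'_k=v'_kT-w'_k$. We have to show that $D=y'_j-y_i$ is positive.

\smallskip\noindent\textit{Case A: $j\ge i+4$.} Let $a<a'\le j-1$. The lines with indices $a$ and $a'$ of one row meet at some $c\le T/2$. Since $T-c\ge c$, Property~\ref{prp:lines} gives
\[
y_{a'}-y_a\ge w_{a'}-w_a\qquad\text{and}\qquad y'_{a'}-y'_a\ge w'_{a'}-w'_a .
\]
It also gives $y'_j>y'_{j-1}$. Moreover, $v'_{k+1}>v_k$ implies $y'_{k+1}-y_k>-(w'_{k+1}-w_k)$. For $i\le k\le j-2$, we sum these estimates along $y_i,y_k,y'_{k+1},y'_{j-1},y'_j$ and obtain
\[
D>(w_k-w_i)-(w'_{k+1}-w_k)+(w'_{j-1}-w'_{k+1}).
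\]
The average of this inequality for $k=i$ and for $k=j-2$ reads $D>w_{j-2}-w'_{i+1}$. The right-hand side is positive because $j-2>i+1$.

\smallskip\noindent\textit{Case B: $i\ge j+4$.} Let $j+1\le a<a'$. The lines with indices $a$ and $a'$ of one row meet at some $c\ge2T$. Since $c-T\ge T$, Property~\ref{prp:lines} gives
\[
y_a-y_{a'}\ge T(v_{a'}-v_a)\qquad\text{and}\qquad y'_a-y'_{a'}\ge T(v'_{a'}-v'_a).
\]
It also gives $y'_j>y'_{j+1}$. Moreover, $w_{k+1}>w'_k$ implies $y'_k-y_{k+1}>-T(v_{k+1}-v'_k)$. For $j+1\le k\le i-1$, we sum along $y_i,y_{k+1},y'_k,y'_{j+1},y'_j$ and obtain
\[
D/T>(v_i-v_{k+1})-(v_{k+1}-v'_k)+(v'_k-v'_{j+1}).
\]
The average for $k=j+1$ and for $k=i-1$ reads $D/T>v'_{i-1}-v_{j+2}$. The right-hand side is positive because $i-1>j+2$.\qed
\end{proof}

\noindent Let $\mathcal F$ be a non-empty aligned family of rows of length $16M$, where $M\ge2$. For $k=1,\dots,4M$, let
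\[
X_k=\{p_{e_{4k}} : (e_i)\in\mathcal F\},
\]
and let $A=\{1,5,\dots,4M-3\}$. The \emph{core} $\Omega$ of $\mathcal F$ is the intersection of the interiors of the projections of its host faces. It is a convex set.

\begin{lemma}\label{lem:core}
For distinct $a,c\in A$, every segment from a point of $X_a$ to a point of $X_c$ meets $\Omega$. In particular, $\Omega\ne\emptyset$.
\end{lemma}
\begin{proof}
Pick any one point from each set $X_k$. These points are ordered by $t$. By Lemma~\ref{lem:above}, each lies on a line that has all the others strictly above it. Hence, they are the corners of a convex polygon, in the order of their indices.

Let $a<c$, $q_a\in X_a$ and $q_c\in X_c$. Pick $q_{a+2}\in X_{a+2}$ and $q_{c+2}\in X_{c+2}$. The segments $q_aq_c$ and $q_{a+2}q_{c+2}$ cross at a point $o$.

Now consider any row of $\mathcal F$. Its points in $X_{a+1},X_{a+3},X_{c+1},X_{c+3}$ span a quadrilateral $U$ inside the projection of its host face. The corners of $U$ alternate with the four points $q$ along a convex octagon. Thus, the line through any side of $U$ has three of the points $q$ strictly on the same side as $U$. One of the two segments therefore lies strictly on that side, and so does $o$. It follows that $o$ is interior to $U$. As the row was arbitrary, $o\in\Omega$.\qed
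\end{proof}

%======================================================
\subsection{Stacking the host faces}\label{ssec:stack}
%======================================================

The host faces of an aligned family lie one over another above the core, whereas Property~\ref{prp:planes} makes their planes cross. We now play these two facts against each other. Put $\eta(M)=\log(3M)/M$, and note that $\eta(M)\to0$ as $M\to\infty$.

\begin{lemma}\label{lem:stack}
Let $M\ge2$, and let $\mathcal F$ be an aligned family of pairwise disjoint rows of length $16M$. If its rows meet $\sigma$ clusters in total, then $|\mathcal F|\le M N^{\eta(M)}\sigma$.
\end{lemma}
\begin{proof}
Assume $\mathcal F\ne\emptyset$. Distinct host faces $P$ and $P'$ of $\mathcal F$ have disjoint relative interiors. So $z_P-z_{P'}$ has no zero in the non-empty convex set $\Omega$, and its sign is constant there. Order the host faces by their values on $\Omega$, and consider the binary blocks of this order.

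For each block with two children, let $\zeta$ be the average of the functions $z_P$ of the last face of the lower child and the first face of the upper child. If the block has depth $d$, define
\[
g_{P,d}=\begin{cases}\zeta-z_P&\text{for $P$ in the lower child,}\\ z_P-\zeta&\text{for $P$ in the upper child.}\end{cases}
\]
Each $g_{P,d}$ is affine and positive on $\Omega$. For $a\in A$, say that $P$ is \emph{exposed at $(d,a)$} if $g_{P,d}$ is defined and is non-positive at some point of $X_a$.

For given $P$ and $d$, this happens for at most one $a\in A$. Indeed, otherwise $g_{P,d}$ would be non-positive on a segment that meets $\Omega$ by Lemma~\ref{lem:core}. There are $H$ depths and $|A|=M$. Hence, each $P$ has an index $a(P)\in A$ such that $P$ is exposed at $(d,a(P))$ for at most $H/M$ depths $d$.

Charge each row $(e_i)$, with host face $P$, to the pair $(a,s)$ in which $a=a(P)$ and $s$ is the cluster of $e_{4a}$. There are at most $M\sigma$ such pairs. Fix one of them. The rows charged to it are disjoint, so they have distinct host faces by Property~\ref{prp:clusters}. Let $\mathcal P$ be the set of these faces. It remains to show that $|\mathcal P|\le N^{\eta(M)}$.

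Consider a block, of depth $d$, that has two children meeting $\mathcal P$. Let $P\in\mathcal P$ be in the lower child and $P'\in\mathcal P$ in the upper child. By Property~\ref{prp:planes}, the function
\[
g_{P,d}+g_{P',d}=z_{P'}-z_P
\]
is non-positive at a point of $X_a$. So $P$ or $P'$ is exposed at $(d,a)$. Since this holds for every such pair, one of the two children has all of its members in $\mathcal P$ exposed at $(d,a)$. \emph{Mark} exactly one child with this property, and do so for every such block.

Encode $P\in\mathcal P$ by the set of depths $d$ for which $P$ lies in a marked child of a block of depth $d$. Two faces of $\mathcal P$ have different codes, because exactly one of them is in the marked child of the block at which they separate. Every code has at most $H/M$ elements, because $a(P)=a$. Therefore,
\[
|\mathcal P|\le\sum_{i\le H/M}\binom Hi\le M^{H/M}\Bigl(1+\frac1M\Bigr)^{H}\le(3M)^{H/M}=N^{\eta(M)},
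\]
as required.\qed
\end{proof}

%======================================================
\subsection{Decomposition into aligned families}\label{ssec:decomposition}
%======================================================

\begin{lemma}\label{lem:decomposition}
For all positive integers $L$ and $h$, there is a number $R=R(L,h)$ with the following property, where $B=\lceil N^{1/h}\rceil$. After discarding at most $RK$ creases of each host chain, $E^+$ can be partitioned into rows of length $L$, and the rows into aligned families, so that every cluster meets the rows of at most $4h^3B^{6L+1}$ families.
\end{lemma}
\begin{proof}
All blocks in this proof use $h$ digits in base $B$. We form the rows greedily. Suppose that a chain is the host of unused creases of $E^+$ in more than $R$ slabs. Choose one such crease in each of these slabs, and thin out the resulting sequence in three steps. Each step leaves a sequence of any prescribed length, provided that its input is long enough in terms of this length and $h$. Hence, a suitable $R(L,h)$ allows us to end with exactly $2L$ creases.

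\smallskip\noindent\textit{Step 1.} By Lemma~\ref{lem:blocks}(ii), we may assume that the slabs of the creases are spread in the ordered set of all slabs. Let $Z$ be the block that witnesses this. The \emph{span} of a child of $Z$ is the smallest interval of the $t$-axis containing its slabs. The spans are disjoint open intervals, and our creases lie in distinct spans.

\smallskip\noindent\textit{Step 2.} Take the left endpoint of the first of these spans and the right endpoints of all of them. Between any two of these numbers lies the span of one of our creases. Color each triple $\alpha<\beta<\gamma$ of the numbers according to whether $\beta-\alpha\le\gamma-\beta$. By Ramsey's theorem, there is a monochromatic subset of any prescribed size $2q+1$. Reversing the $t$-axis if necessary, we may write it as $\beta_0<\dots<\beta_{2q}$ and assume that all its triples satisfy the inequality. We keep this orientation for the current row. With $\tau=\beta_0$, we have $\beta_{i+1}-\tau\ge2(\beta_i-\tau)$.

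For $i=1,\dots,q$, keep one crease whose span $I_i$ is contained in $(\beta_{2i-1},\beta_{2i})$. Then
\begin{equation}\label{eq:doubling}
0<2(t-\tau)\le t'-\tau\qquad\text{for all } t\in I_i,\ t'\in I_j\text{ with } i<j .
\end{equation}

\smallskip\noindent\textit{Step 3.} Let $e_1,e_2,\dots$ be the remaining creases from left to right, and let $f_i$ be the leftmost crease of the cluster of $e_i$. By Property~\ref{prp:first},
\begin{equation}\label{eq:interlace}
v_{e_i}\le v_{f_i}<v_{e_j}\quad\text{and}\quad w^\tau_{e_i}\le w^\tau_{f_i}<w^\tau_{e_j}\qquad\text{for } i<j .
\end{equation}
In particular, the sequences $(v_{f_i})$ and $(w^\tau_{f_i})$ are strictly increasing. Apply Lemma~\ref{lem:blocks}(ii) twice and renumber. We obtain creases $e_1,\dots,e_{2L}$ such that $(v_{f_i})$ is spread in $\{v_e:e\in E\}$ and $(w^\tau_{f_i})$ is spread in $\{w^\tau_e:e\in E\}$. Both \eqref{eq:doubling} and \eqref{eq:interlace} still hold.

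\smallskip The new row is $(e_2,e_4,\dots,e_{2L})$, and only its creases become used. Its \emph{label} consists of the orientation, the number $\tau$, and the types of three sequences of length $2L$: the slabs of the $e_i$, the values $v_{f_i}$, and the values $w^\tau_{f_i}$. When no further row can be formed, each host chain has unused creases in at most $R$ slabs, and hence at most $RK$ unused creases.

We claim that the rows with a given label form an aligned family. Consider two of them, and use primes for the second. They have the same spans and the same $\tau$, so \eqref{eq:doubling} gives the first condition of Definition~\ref{def:aligned}. For even indices $i<j$, we have
\[
v_{e_i}\le v_{f_i}<v_{f'_{j-1}}<v_{e'_j}.
\]
The outer inequalities come from \eqref{eq:interlace}. The middle one holds because $i<j-1$ and the two sequences have the same type. The same argument applies to $w^\tau$, which proves the claim.

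Finally, fix a cluster $s$ and count the labels of the rows that meet it. There are two orientations. The slab of $s$ occurs in the first sequence, so by Lemma~\ref{lem:blocks}(iii) this sequence has at most $hB^{2L}$ possible types. The type determines $Z$, and $\tau$ is one of the at most $2B$ endpoints of the spans of its children. The orientation and $\tau$ determine the two ordered sets of Step~3 and the leftmost crease $f$ of $s$. Since $v_f$ occurs in the second sequence and $w^\tau_f$ in the third, each of them has at most $hB^{2L}$ possible types. The product of these numbers is $4h^3B^{6L+1}$.\qed
\end{proof}

%======================================================
\subsection{The bound for one slab system}\label{ssec:slabs}
%======================================================

We can now prove Theorem~\ref{thm:slabs}. Given $\delta>0$, choose $M\ge2$ with $\eta(M)\le\delta/4$, put $L=16M$, and choose $h$ with $(6L+1)/h\le\delta/4$. The constants hidden below depend only on $\delta$. Since $B\le 2N^{1/h}$, we have $B^{6L+1}=O(N^{\delta/4})$.

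First suppose that $E$ is two-sided and that its creases lie on $n'$ chains in total. Apply Lemma~\ref{lem:decomposition}. There are at most $4Hm$ clusters, so the number of pairs of a family and a cluster that it meets is $O(HN^{\delta/4}m)$. Summing Lemma~\ref{lem:stack} over the families shows that there are $O(HN^{\delta/2}m)$ rows. Each row has $L$ creases, and at most $RKn'$ creases were discarded. This bounds $|E^+|$, and the reflection $x\mapsto-x$ gives the same bound for $E\setminus E^+$. Thus,
\begin{equation}\label{eq:twosided}
|E|=O\bigl(HN^{\delta/2}m+Kn'\bigr).
\end{equation}

In general, partition $E$ by Lemma~\ref{lem:twosided} and apply \eqref{eq:twosided} to each part, with the same slabs. Every chain, and hence every piece, has creases in at most $H+1$ parts. The sum of the bounds is therefore
\[
O\bigl(H^2N^{\delta/2}m+HKn\bigr)=O\bigl(N^\delta(m+Kn)\bigr),
\]
since $H=\log N$. This proves Theorem~\ref{thm:slabs}.

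%======================================================
\subsection{Refining the slabs and final analysis}\label{ssec:final}
%======================================================

Choose numbers $\theta_0<\dots<\theta_N$ such that the $t$-coordinate of every vertex lies in an open interval $(\theta_i,\theta_{i+1})$, and each of these intervals contains at most one such coordinate. For $0\le j\le H$, the slabs of \emph{level} $j$ are the $2^j$ intervals
\[
\bigl(\theta_{i2^{H-j}},\ \theta_{(i+1)2^{H-j}}\bigr),\qquad 0\le i<2^j .
\]
Let $m_j$ be the number of pairs of a chain and a slab of level $j$ in which this chain has a vertex. A chain is monotone, so its contribution to $m_j$ is one more than the number of its edges with endpoints in different slabs of level $j$. In particular, $m_j\ge m_0=2n$, and $m_H$ is at least the number of edges of the surface.

Given $\varepsilon>0$, put $r=\lceil4/\varepsilon\rceil$, $\delta=1/r^2$ and $k=\lceil H/r\rceil$. Let $C$ be the constant of Theorem~\ref{thm:slabs}.

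\runin{One refinement.} Let $j<j'\le\min\{j+k,H\}$. Let $F$ be the set of edges whose endpoints lie in the same slab of level $j$ but in different slabs of level $j'$, and let $E$ be the set of creases in $F$. The difference $m_{j'}-m_j$ counts each edge of $F$ once for each chain on which it lies. There are $b$ boundary edges and at most $3n$ further edges that are not creases. Hence,
\[
m_{j'}-m_j\le2|E|+b+6n .
\]
The slabs of level $j$ and the set $E$ form a slab system with at most $m_j$ pieces. Each slab of level $j$ is divided into at most $2^k$ slabs of level $j'$, so each piece has fewer than $2^k$ creases. Theorem~\ref{thm:slabs} gives $|E|\le CN^\delta(m_j+2^kn)$. Put $\Phi_j=m_j+2^kn+b$. Since $b+6n\le3\Phi_j$, we obtain
\[
\Phi_{j'}\le\bigl(4+2CN^\delta\bigr)\,\Phi_j .
\]

\runin{Edge bound.} At most $r$ refinements lead from level $0$ to level $H$. Moreover, $2^k\le2N^{1/r}$ implies $\Phi_0\le4N^{1/r}(n+b)$. The number of edges is therefore at most
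\[
\Phi_H\le\bigl(4+2CN^{1/r^2}\bigr)^r\cdot4N^{1/r}(n+b)=O\bigl(N^{2/r}(n+b)\bigr),
\]
with a constant that depends only on $\varepsilon$. As $N<4n^2$ and $4/r\le\varepsilon$, this is $O(n^\varepsilon(n+b))$, and Theorem~\ref{thm:main} follows.

\runin{Genus bound.} For a closed connected $2$-manifold we have $b=0$, so its genus is $O(n^{1+\varepsilon})$ for every $\varepsilon>0$. The surfaces of~\cite{MSW} with $p=\lfloor\log n\rfloor$ have at most $n$ faces and genus $\Omega(n\log n)$. Finally, if all faces have at least $p$ sides, then $pn/2\le C_\varepsilon n^{1+\varepsilon}$, that is, $n\ge(p/(2C_\varepsilon))^{1/\varepsilon}$ for every $\varepsilon>0$. This proves Corollary~\ref{cor:genus}.

%======================================================
\section{Conclusions and Open Problems}\label{sec:conclusions}
%======================================================

The largest number of edges and the largest genus of a closed polyhedral surface in $\R^3$ with at most $n$ convex faces are both $n^{1+o(1)}$. This determines the exponent, but not the exact order of growth. The following questions remain.

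\begin{itemize}
\item Is the maximum genus $\Theta(n\log n)$? Our use of Ramsey's theorem makes $C_\varepsilon$ grow very quickly, and we do not obtain a bound of the form $n\log^{O(1)}n$.
\item Does the adjacency graph have $n^{1+o(1)}$ edges regardless of the number of boundary edges? This is the general setting of~\cite{Arseneva,Schulz}. By Theorem~\ref{thm:main}, a surface with $n^{1+c}$ adjacencies, for a fixed $c>0$, must have at least $n^{1+c-o(1)}$ boundary edges.
\item Must a closed surface whose faces all have at least $p$ sides have $2^{\Omega(p)}$ faces?
\end{itemize}

\end{document}
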